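\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{rem}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_{p}}
\newcommand{\Ob}{\mathcal{O}_{b}}

\title{On the growth of the threshold for consecutive\\ primitive elements in a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  \noindent
  Let $q_{0}(n)$ be the order of the largest finite field of characteristic at least $n$ that does
  not contain $n$ consecutive primitive elements. We prove that
  $n^{2/3}\log n\ll\log q_{0}(n)\ll n\log n$. The previous upper bound for $\log q_{0}(n)$ was
  exponential in~$n$. The lower bound lies beyond the range of Weil's estimate. It rests on showing
  that a non-constant square-free polynomial over $\F_{p}$ of degree at most $p^{2/3}/1000$ takes a
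  positive proportion of its values among the quadratic residues, and a positive proportion among
  the non-residues.
\end{abstract}

\section{Introduction}

Let $\F_{q}$ be a finite field of characteristic $p$, and let $2\leq n\leq p$. By $n$ consecutive
primitive elements we mean generators $g,g+1,\ldots,g+n-1$ of the group $\F_{q}^{*}$.
Carlitz~\cite{Carlitz} proved that, for each $n$, only finitely many such fields lack them. Write
$q_{0}(n)$ for the order of the largest. It is known that $q_{0}(2)=7$
(Cohen~\cite{Cohen1,Cohen2,Cohen3}), that $q_{0}(3)=169$ (Cohen, Oliveira e Silva and
Trudgian~\cite{COT}) and that $q_{0}(4)=2401$ (Jarso and Trudgian~\cite{JT}).

Jarso and Trudgian ask how $q_{0}(n)$ grows with~$n$. Improving on Tanti and
Thangadurai~\cite{Tanti}, the authors of~\cite{COT} obtained
\begin{equation}\label{old}
  q_{0}(n)\leq\exp(2^{2.77n}),\quad(n\geq 11).
\end{equation}
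We know of no general lower bound in print. Our principal aim is to prove
\begin{thm}\label{main}
  For all sufficiently large $n$,
  \[
    n^{n^{2/3}/1001}\leq q_{0}(n)\leq n^{101n}.
  \]
\end{thm}
Thus $\log q_{0}(n)$ lies between two fixed powers of~$n$. The lower bound is the deeper of the two.
On taking norms, a long run of primitive elements of $\F_{p^{d}}$ yields a polynomial of degree $d$
over $\F_{p}$ nearly all of whose values are quadratic non-residues. Weil's estimate forbids this
only for $d$ up to about $\sqrt{p}$, and so gives the exponent $1/2$ in place of~$2/3$. We pass that
barrier in
\begin{thm}\label{poly}
  Let $p$ be an odd prime and let $f\in\F_{p}[T]$ be square-free of degree $d$, where
  $1\leq d\leq p^{2/3}/1000$. Then $f(b)$ is a quadratic residue for at least $10^{-5}p$ elements
  $b\in\F_{p}$, and a quadratic non-residue for at least $10^{-5}p$ elements $b\in\F_{p}$.
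\end{thm}
In particular, a hyperelliptic curve over $\F_{p}$ with no rational point has genus $\gg p^{2/3}$.
It matters that $p$ is prime: over a field of order $Q^{2}$ the square-free polynomial $T^{Q}+T$
takes only square values.

The upper bound in Theorem~\ref{main} comes from the following criterion, in which $\omega(q-1)$ is
the number of distinct primes dividing $q-1$.
\begin{thm}\label{sieve}
  Suppose $2\leq n\leq p$ and $q>(\omega(q-1)+1)^{100n}$. Then $\F_{q}$ contains $n$ consecutive
  primitive elements.
\end{thm}

The proof of Theorem~\ref{poly} is a form of Stepanov's method~\cite{Stepanov}. The closest earlier
work is that of Hanson and Petridis~\cite{HP} and, above all, of A.~Cochrane~\cite{Cochrane}, who
recently showed that the Paley graph of prime order $p$ has clique number $O(p^{2/5})$. Those papers
concern translates of a linear polynomial. We share with them the idea of treating many translates
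at once, weighted by polynomials in the translation parameter, and with~\cite{Cochrane} the
observation that a first-order differential equation almost preserves such weights. As
in~\cite{Cochrane,CCS}, the method is run in reverse: the contradiction is drawn from having too many
relations on the graph of Frobenius. The proof of Theorem~\ref{sieve} uses the Brun--Hooley sieve,
as presented by Ford and Halberstam~\cite{FH}, in place of the sieve behind~(\ref{old}). No attempt
has been made to optimise the constants.

We prove Theorem~\ref{sieve} in Section~\ref{sec:sieve}. Sections~\ref{sec:aux} and~\ref{sec:frob}
contain the lemmas needed for Theorem~\ref{poly}, and the proofs of Theorems~\ref{main}
and~\ref{poly} are completed in Section~\ref{sec:proof}. We have not determined the true order of
$\log q_{0}(n)$, and we say in Section~\ref{sec:conj} what we expect it to be.

\section{Character sums and a sieving inequality; proof of Theorem~\ref{sieve}}\label{sec:sieve}

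We use Weil's theorem in the following form~\cite[Thm.\ 5.41]{LN}. If $\chi$ is a multiplicative
character of $\F_{q}$ of order $k>1$, and $h\in\F_{q}[T]$ has $\nu\geq1$ distinct roots and is not
a constant multiple of a $k$th power, then
\begin{equation}\label{weil}
  \Bigl|\sum_{g\in\F_{q}}\chi(h(g))\Bigr|\leq(\nu-1)\sqrt{q}.
\end{equation}

Let $l_{1}<\cdots<l_{\omega}$ be the primes dividing $q-1$, and let $X$ be the set of the $q-n$
elements $g$ for which $g,\ldots,g+n-1$ are non-zero. For $1\leq i\leq\omega$ and $0\leq j<n$ say
that the \emph{event} $(i,j)$ occurs at $g\in X$ if $g+j$ is an $l_{i}$th power. We seek an element
of $X$ at which no event occurs.

\begin{lem}\label{events}
  Let $S$ be a set of events. The number of $g\in X$ at which they all occur differs from
  $(q-n)\prod_{(i,j)\in S}l_{i}^{-1}$ by at most $n\sqrt{q}$.
\end{lem}
\begin{proof}
  The indicator function of $(i,j)$ is the average of $\chi(g+j)$ over the $l_{i}$ characters of
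  order dividing~$l_{i}$. The number in question is therefore an average of sums
  $\sum_{g\in X}\psi_{0}(g)\cdots\psi_{n-1}(g+n-1)$. Since the $l_{i}$ are distinct primes, the
  $\psi_{j}$ are all trivial for exactly one choice of the characters. Each of the other sums is at
  most $n\sqrt{q}$ in modulus, by~(\ref{weil}).
\end{proof}

Put $y_{t}=2^{2^{t}}$, and let $J\geq0$ be least with $y_{J}\geq\omega$. Divide the events into
blocks $0,\ldots,J$, where block $0$ consists of those with $i\leq2$, and block $t\geq1$ of those
with $y_{t-1}<i\leq y_{t}$. The $i$th prime exceeds $i\log i$ by Rosser's theorem~\cite{Rosser}, and
$\int_{y}^{y^{2}}dx/(x\log x)=\log2$. Hence $\sum l_{i}^{-1}\leq1$, where the sum is over the
indices $i$ of any one block.

Let $N_{t}=N_{t}(g)$ count the events of block $t$ occurring at $g$, and set
\[
  k_{t}=6n+2(J-t),\qquad U_{t}=\sum_{h=0}^{k_{t}}(-1)^{h}\binom{N_{t}}{h},\qquad
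  B_{t}=\binom{N_{t}}{k_{t}+1}.
\]
If $N_{t}=0$ then $U_{t}=1$. Otherwise, as $k_{t}$ is even, $U_{t}=\binom{N_{t}-1}{k_{t}}$ lies
between $0$ and~$B_{t}$. Consequently
\[
  W(g)=\prod_{t}U_{t}-\sum_{t}B_{t}\prod_{t'\neq t}U_{t'}
\]
can be positive only when no event occurs at~$g$.

\begin{proof}[Proof of Theorem~\ref{sieve}]
  Expand $W$ as a sum of terms, each of which is $\pm1$ times the indicator function that all events
  in some set $S$ occur. Block $t$ has at most $ny_{t}$ events, so the number of its subsets of size
  at most $k_{t}+1$ does not exceed
  $y_{t}^{k_{t}+1}(1+1/y_{t})^{ny_{t}}\leq3^{n}y_{t}^{k_{t}+1}$. Also
  $\sum_{t}2^{t}(k_{t}+1)\leq2^{J}(12n+6)$. The number of terms is thus at most
  \[
    M=(J+2)\,3^{n(J+1)}\,y_{J}^{12n+6}.
  \]
  By Lemma~\ref{events}, $\sum_{g\in X}W(g)\geq(q-n)\mathbb{E}W-Mn\sqrt{q}$, where $\mathbb{E}$
  denotes expectation when the events $(i,j)$ are made independent with probabilities~$l_{i}^{-1}$.

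  Since $1-x\geq4^{-x}$ for $0\leq x\leq1/2$, the probability that $N_{t}=0$ is at least $4^{-n}$,
  whence $\mathbb{E}U_{t}\geq4^{-n}$. Moreover
  $\mathbb{E}B_{t}\leq n^{k_{t}+1}/(k_{t}+1)!\leq2^{-k_{t}-1}$. It follows that
  $\sum_{t}\mathbb{E}B_{t}/\mathbb{E}U_{t}\leq1/2$, and so, the blocks being independent,
  $\mathbb{E}W\geq\frac12\,4^{-n(J+1)}$. As $q\geq2n$, the sum of $W(g)$ is positive provided that
  \[
    \sqrt{q}>4n(J+2)\,12^{n(J+1)}\,y_{J}^{12n+6}.
  \]
  Now $4n\leq y_{J}^{2n}$, $J+2\leq y_{J}$ and $12^{J+1}\leq y_{J}^{4}$, so the right side is at
  most $y_{J}^{18n+7}\leq y_{J}^{22n}$. Finally, $y_{J}\leq(\omega+1)^{2}$ by the choice of~$J$.
\end{proof}

\section{Auxiliary polynomials and a zero estimate}\label{sec:aux}

In this section and the next, $f\in\F_{p}[T]$ is square-free of degree $d$, with
\begin{equation}\label{range}
  \sqrt{p}/2<d\leq p^{2/3}/1000.
\end{equation}
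This forces $p^{1/6}>500$, and hence $d<10^{-8}p$. Define
\[
  m=1000d,\qquad e=\Bigl\lfloor\frac{p}{50d}\Bigr\rfloor,\qquad
  r=\Bigl\lceil\frac{p}{15}\Bigr\rceil,\qquad R=r+ed.
\]
From~(\ref{range}) we have
\begin{equation}\label{params}
  \frac{p}{60d}\leq e\leq d,\qquad 1001d<p,\qquad 5(2R+d)<p.
\end{equation}

Let $K=\Fb(x)$ be a field of rational functions, and put $F(T,Y)=f(x+T+Y)\in K[T,Y]$. For
$a\in\F_{p}$ write $F_{a}=F(a,Y)$, and let
\[
  u_{a}=\bigl(F_{a}/f(x+a)\bigr)^{1/2}\in K[[Y]]
\]
be the square root with constant term~$1$. It is given by the binomial series, whose coefficients
lie in $\mathbb{Z}[1/2]$.

Call a vector $P=(P_{a})_{a\in\F_{p}}$ of polynomials in $K[Y]$ \emph{admissible} if there is a
polynomial $G\in K[T,Y]$, with $\deg_{T}G<r$, such that
\begin{equation}\label{adm}
  P_{a}u_{a}\equiv F_{a}^{e}\,G(a,Y)\pmod{Y^{m}},\quad(a\in\F_{p}).
\end{equation}
The admissible vectors form a $K[Y]$-module, and admissibility depends only on $P$ modulo~$Y^{m}$.
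Let $\Lambda_{s}$ be the $K$-space of admissible vectors whose entries have degree less than $s$ in
$Y$, and let $\lambda(s)$ be its dimension. As $u_{a}$ and $F_{a}$ are units of $K[[Y]]$, and
$r\leq p$, each of $P$ and $G$ determines the other modulo~$Y^{m}$. Hence
\begin{equation}\label{dims}
  \lambda(m)=rm,\qquad \lambda(s)-\lambda(s-1)\leq p.
\end{equation}
We first show that there are no admissible vectors of low degree.

\begin{lem}\label{zero}
  We have $\lambda(490d)=0$.
\end{lem}
\begin{proof}
  Suppose that $P\in\Lambda_{490d}$ is non-zero, and put $G_{0}=F^{e}G$, so that
  $\deg_{T}G_{0}<R$. Let $D\in K[T,Y]$ be the remainder of $G_{0}^{2}$ modulo~$Y^{m}$. The
  polynomial $P_{a}^{2}F_{a}$ has degree less than $981d$, so squaring~(\ref{adm}) gives
  \begin{equation}\label{square}
    D(a,Y)=P_{a}^{2}F_{a}/f(x+a),\quad(a\in\F_{p}).
  \end{equation}
  In particular $D\neq0$. For $j\geq981d$ the coefficient of $Y^{j}$ in $D$ is a polynomial in $T$ of
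  degree less than $2R<p$ which vanishes on~$\F_{p}$. Therefore $\deg_{Y}D<981d$.

  Factorise $DF=CBE^{2}$ in $K[T,Y]$, where $C\in K[T]$ and $B$ is a product of distinct irreducible
  polynomials, each of positive degree in~$Y$. We claim that this product is empty. Suppose instead
  that $\nu=\deg_{Y}B\geq1$, and put $R_{1}=2R+d$, which bounds $\deg_{T}(DF)$. Because
  $\nu<982d<p$, the polynomial $B$ is separable over~$K(T)$. The resultant of $B$ and
  $\partial B/\partial Y$ with respect to $Y$ is thus a non-zero polynomial in $T$, and its degree is
  less than $2\nu R_{1}$.

  For at least $p-R_{1}$ elements $a\in\F_{p}$, the leading coefficient of $DF$ in $Y$ does not
  vanish at $T=a$. For each of these, $B(a,Y)$ has degree $\nu$ and, by~(\ref{square}), is a scalar
  multiple of a square in~$K[Y]$. It therefore shares with its derivative a factor of degree~$\nu/2$.
  So the Sylvester matrix has corank at least $\nu/2$ at $T=a$, and the resultant vanishes there to
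  order at least~$\nu/2$. We obtain $(p-R_{1})\nu/2<2\nu R_{1}$, contrary to~(\ref{params}). This
  proves the claim.

  Up to a constant, $F$ is the product of the distinct linear polynomials $x+T+Y-\alpha$, where
  $\alpha$ runs over the roots of~$f$. None of these divides $C$, so $F$ divides $E$, and
  $D=CFE_{1}^{2}$ for some $E_{1}\in K[T,Y]$. Fix $\alpha$, put $U=x+T-\alpha$, and regard all our
  polynomials as elements of $K[U,Y]$. The homogeneous part of lowest degree of $F$ is
  $f'(\alpha)(U+Y)$, and that of $C$ is a multiple of a power of~$U$. So $U+Y$ divides the lowest
  homogeneous part of $D$ to an odd power. If this part had degree less than $m$, it would also be
  the lowest homogeneous part of $G_{0}^{2}$, which is a square. Hence every monomial $U^{i}Y^{j}$
  of $D$ has $i+j\geq m$, and so $i>19d$. This holds for each of the $d$ roots $\alpha$, whence
  $\deg_{T}D>19d^{2}>p$, a contradiction.
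\end{proof}

\begin{rem}
  The separability of $B$ is the essential use of the primality of~$p$. Over a field of order $Q^{2}$
  an irreducible factor of $B$ may be a polynomial in $T$ and~$Y^{Q}$.
\end{rem}

Put $z=x^{p}-x\in K$. The substitution $Y=z$ replaces $x+Y$ by~$x^{p}$, and Lemma~\ref{zero} implies
that it leaves many independent vectors.

\begin{lem}\label{eval}
  The image of $\Lambda_{990d}$ in $K^{p}$ under the substitution $Y=z$ has dimension at least
  $2r-p/50$.
\end{lem}
\begin{proof}
  By~(\ref{dims}), $\lambda(990d)\geq1000dr-10dp$. In view of Lemma~\ref{zero} there is an $s$ with
  $490d<s\leq990d$ and $\lambda(s)-\lambda(s-1)\geq2r-p/50$. If $P\in\Lambda_{s}$ vanishes at $Y=z$
  then $P/(Y-z)$ lies in $\Lambda_{s-1}$, since $Y-z$ is invertible modulo~$Y^{m}$. So the kernel of
  the substitution on $\Lambda_{s}$ has dimension at most $\lambda(s-1)$.
\end{proof}

\section{Rank inequalities and estimates}\label{sec:frob}

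For $H=(H_{a})\in K^{p}$ define
\[
  \sigma(H)=\Bigl(\,\sum_{a\in\F_{p}}a^{i}H_{a}\Bigr)_{0\leq i<p-R},
\]
with $0^{0}=1$. By Vandermonde's determinant $\sigma$ has rank $p-R$. Since $\sum_{a}a^{i}=0$ for
$0\leq i\leq p-2$, its kernel is the $R$-dimensional space of vectors $(h(a))_{a}$ with $h\in K[T]$
of degree less than~$R$.

Let $V=\Lambda_{991d}$. For $P\in V$ and $0\leq j<e$ put
\[
  H_{j,a}(P)=f(x+a)^{(p-1)/2}\,\frac{\partial^{j}P_{a}}{\partial Y^{j}}(z),\qquad
  \Psi_{j}(P)=\sigma\bigl((H_{j,a}(P))_{a}\bigr).
\]
Then $\Psi=(\Psi_{0},\ldots,\Psi_{e-1})$ is a $K$-linear map on~$V$. We shall estimate its rank from
both sides, beginning with

\begin{lem}\label{lower}
  The rank of $\Psi$ is at least $2ep/75$.
\end{lem}
\begin{proof}
  By Lemma~\ref{eval}, $\Psi_{0}$ is injective on some subspace $V_{0}$ of $\Lambda_{990d}$ with
  \[
    \dim V_{0}\geq2r-\frac{p}{50}-R=r-ed-\frac{p}{50}\geq\frac{2p}{75}.
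  \]
  Take $P^{(0)},\ldots,P^{(e-1)}\in V_{0}$, not all zero, and let $j$ be least with $P^{(j)}\neq0$.
  Since $e\leq d$, the vector $P=\sum_{i}(Y-z)^{i}P^{(i)}$ lies in $V$, and
  $\Psi_{j}(P)=j!\,\Psi_{0}(P^{(j)})\neq0$. Thus the rank of $\Psi$ is at least $e\dim V_{0}$.
\end{proof}

Call $P\in V$ \emph{small} if its entries lie in $\Fb[x,Y]$ and have degree at most $5pd$ in~$x$.
Let $V'$ be the $K$-span of the small vectors.

\begin{lem}\label{height}
  We have $\dim V-\dim V'\leq250000\,d^{2}$.
\end{lem}
\begin{proof}
  Write $P_{a}=f(x+a)^{m+e}Q_{a}$, and take as coordinates the $N=991dp$ coefficients in $K$ of the
  polynomials~$Q_{a}$. Then
  \begin{equation}\label{cleared}
    P_{a}u_{a}F_{a}^{-e}=Q_{a}\,f(x+a)^{m}\bigl(F_{a}/f(x+a)\bigr)^{1/2-e}.
  \end{equation}
  By the binomial series, the coefficient of $Y^{j}$ in the last factor is $f(x+a)^{-j}$ times a
  polynomial in $x$ of degree at most~$jd$. Now $P$ is admissible precisely when, for each $j<m$,
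  the coefficient of $Y^{j}$ in~(\ref{cleared}) is a polynomial function of $a$ of degree less
  than~$r$. This last property is expressed by linear equations with coefficients in~$\F_{p}$. Hence
  $V$ is defined in $K^{N}$ by linear equations whose coefficients are polynomials in $x$ of degree
  at most~$md$, and $N-\dim V$ of these equations suffice.

  Let $L$ be the $\Fb$-space of solutions whose coordinates are polynomials of degree less
  than~$4pd$. Each equation imposes at most $4pd+md$ conditions on such a vector, so
  \[
    \dim_{\Fb}L\geq4pdN-(N-\dim V)(4pd+md)\geq4pd\dim V-Nmd.
  \]
  Every member of $L$ gives a small vector, since $(m+e)d\leq pd$. Some $\dim V'$ of the coordinates
  determine a vector of $V'$, and therefore $\dim_{\Fb}L\leq4pd\dim V'$. It follows that
  $\dim V-\dim V'\leq Nm/(4p)\leq250000\,d^{2}$.
\end{proof}

So far we have made no use of the values of~$f$. Let $Z$ be the set of $b\in\F_{p}$ for which $f(b)$
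is not a non-zero square.

\begin{lem}\label{upper}
  Suppose $|Z|\leq p/2$. Then $\dim\Psi_{j}(V')\leq400|Z|$ for each $j$ with $0\leq j<e$.
\end{lem}
\begin{proof}
  Let $P$ be small. The entries of $\Psi_{j}(P)$ are polynomials in $x$ of degree at most
  \begin{equation}\label{degree}
    pd/2+5pd+991pd=996.5\,pd.
  \end{equation}

  Fix $b\in\F_{p}$, and let $\Ob\subset K$ be the ring of rational functions with no pole at $x=b$.
  Call $a\in\F_{p}$ \emph{good} if $a+b\notin Z$. For good $a$, both $u_{a}$ and $F_{a}$ are units
  of~$\Ob[[Y]]$. Choose $G$ in~(\ref{adm}) with $\deg_{Y}G<m$. Then $G(a,Y)\in\Ob[Y]$ for every
  good~$a$. There are at least $r$ of these, so Lagrange interpolation shows that $G\in\Ob[T,Y]$.

  Let a prime denote differentiation with respect to~$Y$. We have $u_{a}'=u_{a}F_{a}'/(2F_{a})$.
  Thus, if $i,k\geq1$ and $Au_{a}\equiv F_{a}^{i}\,\Gamma(a,Y)\pmod{Y^{k}}$, where $A\in K[Y]$ and
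  $\Gamma\in\Ob[T,Y]$, then
  \[
    A'u_{a}\equiv F_{a}^{i-1}\,\bigl((i-\tfrac12)F'\Gamma+F\Gamma'\bigr)(a,Y)\pmod{Y^{k-1}}.
  \]
  The degree in $T$ of $F^{i-1}((i-\frac12)F'\Gamma+F\Gamma')$ is no larger than that
  of~$F^{i}\Gamma$. Applying this $j$ times to~(\ref{adm}), we find $G_{j}\in\Ob[T,Y]$, independent
  of $a$ and with $\deg_{T}G_{j}<R$, such that
  \begin{equation}\label{diff}
    \frac{\partial^{j}P_{a}}{\partial Y^{j}}\,u_{a}\equiv G_{j}(a,Y)\pmod{Y^{999d}},
    \quad(a\in\F_{p}).
  \end{equation}

  Since $z$ vanishes at $x=b$, for good $a$ we may put $Y=z$ in~(\ref{diff}) and work
  in~$\Fb[[x-b]]$. There
  \[
    u_{a}(z)^{2}=f(x^{p}+a)/f(x+a)=f(x+a)^{p-1}.
  \]
  Both $u_{a}(z)$ and $f(x+a)^{(p-1)/2}$ take the value $1$ at $x=b$, the latter by Euler's
  criterion. They are therefore equal, and
  \[
    H_{j,a}(P)\equiv G_{j}(a,z)\pmod{(x-b)^{999d}}
  \]
  for all good~$a$. The vector $(G_{j}(a,z))_{a}$ lies in the kernel of~$\sigma$. Hence, modulo
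  $(x-b)^{999d}$, the vector $\Psi_{j}(P)$ is an $\Ob$-linear combination of the $|Z|$ constant
  vectors $(a^{i})_{0\leq i<p-R}$ with $a+b\in Z$. These do not depend on~$P$.

  Let $\rho=\dim\Psi_{j}(V')$, which we may suppose exceeds~$|Z|$. Choose $\rho$ small vectors with
  independent images, and take a non-zero $\rho\times\rho$ minor of the matrix having these images
  as columns. By multilinearity in the columns, this minor is divisible by
  $(x-b)^{999d(\rho-|Z|)}$ for every $b\in\F_{p}$. Comparison with~(\ref{degree}) gives
  \[
    999\,pd\,(\rho-|Z|)\leq996.5\,pd\,\rho,
  \]
  and so $\rho\leq400|Z|$.
\end{proof}

\section{Fields without long runs; proofs of Theorems~\ref{main} and~\ref{poly}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
  It is enough to count non-residue values, since $f$ may be multiplied by a non-residue. If
  $d\leq\sqrt{p}/2$ then, by~(\ref{weil}), their number is at least
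  $(p-d-(d-1)\sqrt{p})/2\geq p/4$. Assume therefore that~(\ref{range}) holds.

  Suppose that $|Z|\leq p/60000$. The rank of $\Psi$ is at most
  $\sum_{j}\dim\Psi_{j}(V')+\dim V-\dim V'$, so Lemmas~\ref{lower}, \ref{height} and~\ref{upper}
  give
  \[
    \frac{2ep}{75}\leq\frac{ep}{150}+250000\,d^{2}.
  \]
  Thus $ep/50\leq250000\,d^{2}$. As $e\geq p/(60d)$, we obtain
  $p^{2}\leq7.5\times10^{8}\,d^{3}$, which contradicts~(\ref{range}). Hence $|Z|>p/60000$. At most
  $d<10^{-8}p$ members of $Z$ are roots of $f$, and at all the others $f$ takes a non-residue value.
\end{proof}

We can now exhibit large fields in which no long run exists.

\begin{thm}\label{fields}
  Let $q=p^{d}$, where $p$ is an odd prime and $1\leq d\leq p^{2/3}/1000$. If
  $(1-10^{-5})p<n\leq p$, then $\F_{q}$ does not contain $n$ consecutive primitive elements.
\end{thm}
\begin{proof}
  Suppose that $g,\ldots,g+n-1$ are primitive. Then $g$ has degree $d$ over $\F_{p}$, so
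  $f(T)=\prod_{i=0}^{d-1}(T+g^{p^{i}})$ is a square-free polynomial in $\F_{p}[T]$. For
  $b=0,\ldots,n-1$ we have
  \[
    f(b)^{(p-1)/2}=(g+b)^{(q-1)/2}=-1.
  \]
  So $f(b)$ is a quadratic residue for at most $p-n<10^{-5}p$ elements $b$, contrary to
  Theorem~\ref{poly}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  Let $n$ be large and let $p$ be the least prime with $p\geq n$. By the prime number theorem,
  $n>(1-10^{-5})p$. Theorem~\ref{fields}, with $d=\lfloor p^{2/3}/1000\rfloor\geq n^{2/3}/1001$,
  gives $q_{0}(n)\geq p^{d}\geq n^{n^{2/3}/1001}$.

  For the upper bound, note that $\omega(q-1)\leq\log_{2}q$, the logarithm being to base~$2$. The
  function $\log q/\log(1+\log_{2}q)$ is increasing for large $q$, and at $q=n^{101n}$ it equals
  $(101+o(1))n$. So for large $n$ the hypothesis of Theorem~\ref{sieve} holds whenever
  $q>n^{101n}$.
\end{proof}

\section{Conjectures}\label{sec:conj}

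Were the primitive elements scattered at random, $\F_{q}$ would contain about
$q(\phi(q-1)/(q-1))^{n}$ runs of length~$n$. The ratio $\phi(q-1)/(q-1)$ has minimal order
$1/\log\log q$, up to a constant factor. This heuristic suggests

\begin{conj}\label{C1}
  As $n\to\infty$ we have $\log q_{0}(n)\sim n\log\log n$.
\end{conj}

Theorem~\ref{main} falls short of this on both sides. Our upper bound for $\log q_{0}(n)$ is too
large by a factor of order $\log n/\log\log n$, and our lower bound is too small by a factor
$n^{1/3+o(1)}$. The argument of Section~\ref{sec:proof} would give $\log q_{0}(n)=n^{1+o(1)}$ if
one could establish

\begin{conj}\label{C2}
  For every $\epsilon>0$ and all sufficiently large primes $p$, the conclusion of
  Theorem~$\ref{poly}$ holds for $1\leq d\leq p^{1-\epsilon}$.
\end{conj}

Our exponent $2/3$ arises from comparing the rank of order $p^{2}/d$ in Lemma~\ref{lower} with the
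loss of order $d^{2}$ in Lemma~\ref{height}. We do not see how to improve either by a power of~$p$.

\end{document}
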